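\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\T}{\mathbb T}
\newcommand{\eps}{\varepsilon}\newcommand{\dist}{\operatorname{dist}}
\newcommand{\cA}{\mathcal A}\newcommand{\cN}{\mathcal N}
\newcommand{\cG}{\mathcal G}\newcommand{\cV}{\mathcal V}

\begin{document}

\title{Vertical periodic orbits and Arnold diffusion at every small parameter for twist maps of higher dimensional tori}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
An exact twist map of $\T^2$ has periodic orbits with non-zero vertical rotation number only after all its rotational invariant circles have disappeared. We prove that in higher dimensions there is generically no such threshold. For $d\ge2$ and a $C^r$-generic potential $V$, $2\le r\le\infty$, the standard map of $\T^{2d}$ with potential $\eps V$ has, for \emph{every} sufficiently small $\eps\neq0$, periodic orbits whose momentum increases by any prescribed integer vector. These orbits can be taken almost dense in the torus. So Arnold diffusion occurs with no exceptional value of the small parameter. The proof rests on a non-perturbative result: after adding one generic potential, Arnold's mechanism works at all resonantly locked cohomology classes of all the maps in a finite dimensional family. No normally hyperbolic cylinder is needed.
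\end{abstract}

\section{Introduction and statements of the principal results}

Addas-Zanata \cite{AZ} showed that an exact twist map of $\T^2$ has periodic orbits that climb the cylinder if and only if it has no rotational invariant circle. By KAM theory, smooth nearly integrable maps have no such orbits. In higher dimensions invariant tori do not separate the phase space, and Arnold \cite{Ar} conjectured that typical nearly integrable systems are unstable, however small the perturbation.

For convex Hamiltonians $H_0+\eps H_1$, a form of this conjecture was announced by Mather \cite{Ma3}. It was proved in low dimension by Kaloshin and Zhang \cite{KZ} and by Cheng \cite{Ch} (see also \cite{GM}). In any dimension there are the theorems of Bernard, Kaloshin and Zhang \cite{BKZ} and of Cheng and Xue \cite{CX}. These results are \emph{cusp generic}: the unstable systems form a generic subset of a cusp $\{\eps H_1:0<\eps<\eps_0(H_1)\}$. A last perturbation is made after $\eps$ has been chosen, so for a given $H_1$ they reach only a generic set of values of $\eps$. Here we remove this restriction for the standard maps of $\T^{2d}$.

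\begin{description}
\item[Notation and definitions:]\mbox{}

1) $\T^d=\R^d/\Z^d$. A \emph{generating function} is a $C^2$ function $h:\R^d\times\R^d\to\R$ such that $h(x+m,x'+m)=h(x,x')$ for $m\in\Z^d$, $h/|x'-x|\to\infty$ as $|x'-x|\to\infty$, and the maps $x'\mapsto\partial_1h(x,x')$ and $x\mapsto\partial_2h(x,x')$ are diffeomorphisms of $\R^d$. Its twist map is $(x,-\partial_1h)\mapsto(x',\partial_2h)$. We write $h+V$ for $h(x,x')+V(x)$. A \emph{family} $h_t$ has $t$ in an open subset of a Euclidean space, is $C^2$ in $(t,x,x')$, and is superlinear locally uniformly in $t$.

2) The \emph{standard map} with potential $\eps V$, where $V\in C^2(\T^d)$, is
\[
T_{\eps V}(x,p)=(x+p',p'),\qquad p'=p+\eps\nabla V(x).
\]
It is generated by $\frac12|x'-x|^2+\eps V(x)$, and it induces a diffeomorphism $\overline T_{\eps V}$ of $\T^{2d}$.

3) The \emph{vertical rotation vector} of an orbit $(x_n,p_n)$ is $\lim (p_n-p_0)/n$, if the limit exists.

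4) A \emph{configuration} of length $N\ge1$ is a sequence $x=(x_0,\dots,x_N)$ in $\R^d$. Its \emph{ends} are $x_0$ and $x_N$ modulo $\Z^d$. It is a \emph{cycle of type} $(m,N)$ if $x_N-x_0=m\in\Z^d$. For cohomology classes $c,c'\in\R^d$, put
\[
A_{c,c'}(x)=\sum_{j<N}h(x_j,x_{j+1})+c\cdot x_0-c'\cdot x_N .
\]
Mather's function is $\alpha(c)=-\inf A_{c,c}(x)/N$, the infimum being over cycles. The \emph{excess} of $x$ is $E_c(x)=A_{c,c}(x)+N\alpha(c)$. It is non-negative on cycles.

5) Let $k\in\Z^d\setminus\{0\}$ and $k_0\in\Z$. The class $c$ is \emph{locked} to $(k,k_0)$ if there is $\theta>0$ such that every cycle of type $(m,N)$ with $k\cdot m\neq k_0N$ has excess at least $\theta$. For instance, this holds if $\alpha(c+sk)=\alpha(c)+sk_0$ for all small $|s|$. We call $c$ \emph{locked} if it is locked to some $(k,k_0)$.
\end{description}

Our main result is the following.

\begin{theorem}\label{main}
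Let $d\ge2$ and $2\le r\le\infty$. There is a residual set of $V\in C^r(\T^d)$ with the following property. Given $\eta>0$, there is $\eps_0>0$ such that for every $\eps$ with $0<|\eps|<\eps_0$ and every $w\in\Z^d$, the map $T_{\eps V}$ has an orbit with
\[
x_N\equiv x_0 \pmod{\Z^d},\qquad p_N=p_0+w
\]
for some $N\ge1$, whose projection is $\eta$-dense in $\T^{2d}$. This projection is a periodic orbit of $\overline T_{\eps V}$ with vertical rotation vector $w/N$.
\end{theorem}

Taking for $w$ the coordinate vectors and their opposites, we get:

\begin{corollary}
For these $V$ and all small $\eps\ne0$, there are orbits whose momentum grows linearly. The mean vertical rotation vectors of the invariant measures of $\overline T_{\eps V}$ fill a neighborhood of $0$.
\end{corollary}

The next theorem has no small parameter and assumes no hyperbolicity.

\begin{theorem}\label{general}
Let $h_t$ be a family of generating functions and let $2\le r\le\infty$. There is a residual set of $V\in C^r(\T^d)$ such that the following holds for every $t$. If $c$ and $c'$ belong to a connected set of classes that are locked for $h_t+V$, then the twist map of $h_t+V$ has an orbit with $x_N\equiv x_0$ and $p_N-p_0=c'-c$.
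\end{theorem}

Remarks:

$\bullet$ The papers quoted above treat more general unperturbed Hamiltonians and perturbations than Theorem \ref{main} does. What is new, as far as I know, is that no $\eps$ is excluded, together with the generality of Theorem \ref{general}.

$\bullet$ We obtain no estimate of $N$, and our perturbations are not analytic.

\medskip
The main difficulty is to make minimal heteroclinic orbits isolated for uncountably many classes and parameters at once. Since Cheng and Yan \cite{CY}, this has been done through the H\"older dependence of barrier functions along a normally hyperbolic cylinder. We instead apply the isolation lemma of Mulmuley, Vazirani and Vazirani \cite{MVV} twice. The first application shows that minimal actions are generically approximated within $\eta$ in a time polynomial in $1/\eta$. The second isolates the heteroclinic orbits.

The other ingredients adapt known ideas. Connecting orbits are obtained in the manner of Mather \cite{Ma2} and Bernard \cite{Be1}, using finite covers as in \cite{CP}. The generic finiteness of the number of static classes goes back to \cite{BC}, and its link with semicontinuity to \cite{Be2}. At double resonances we change channel at constant energy, an idea found in \cite{Ch} and, in another form, in \cite{KZ}.

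\section{Basic tools}

Fix $h$ and $c$. A \emph{cover} consists of a finite index subgroup $\Gamma\subset\Z^d$ and a vector $m_0\in\Z^d$. Let $X=\R^d/\Gamma$, with projection $\pi:X\to\T^d$. A configuration $x$ determines the \emph{path} $z_j=x_j-jm_0$ in $X$.

Let $a(z,z')$ be the least excess of a configuration of length one with path $(z,z')$. The excess of a path is $\sum a(z_j,z_{j+1})$. The function $a$ is invariant under deck translations and is $L$-Lipschitz in each variable, for some $L$. A suitably repeated cycle gives a closed path, so the infimum of the mean excess of closed paths is $0$.

Ma\~n\'e's potential $\Phi(z,z')$ is the infimum of the excess of the paths from $z$ to $z'$. It is finite, is $L$-Lipschitz in each variable, and satisfies the triangle inequality. A path is \emph{$\sigma$-optimal} if its excess is at most $\Phi(z_0,z_N)+\sigma$. Its subpaths are then $\sigma$-optimal too.

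The \emph{Aubry set} is $\cA=\{z:\Phi(z,z)=0\}$. The relation $\Phi(z,z')+\Phi(z',z)=0$ divides it into compact \emph{static classes}. A bi-infinite sequence is \emph{semi-static} if its finite subpaths are $0$-optimal. The points of such sequences form the compact \emph{Ma\~n\'e set} $\cN$.

\begin{lemma}\label{cut}
Suppose that two interior points $z_i,z_j$ of a path, with $i<j$, are at distance at most $\rho$. Split the path into $(z_i,\dots,z_{j-1},z_i)$ and $(z_0,\dots,z_i,z_{j+1},\dots,z_N)$. The total excess increases by at most $2L\rho$. In particular, if the path is $\sigma$-optimal, the closed piece has excess at most $\sigma+2L\rho$.
\end{lemma}

\begin{proof}
Only two steps change, each at one endpoint.
\end{proof}

\begin{lemma}\label{facts}\mbox{}
\begin{enumerate}
\item[(a)] $\cA\neq\emptyset$.
\item[(b)] Each $z\in\cN$ satisfies $\Phi(\xi,z)+\Phi(z,\xi')=\Phi(\xi,\xi')$ for some $\xi,\xi'\in\cA$. This equation depends only on the static classes of $\xi$ and $\xi'$.
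\item[(c)] Each static class contains paths of every length with excess at most $\max|\Phi|$. If $(z_j)$ is semi-static and $z_0\in\cA$, then $z_1$ is in the class of $z_0$.
\item[(d)] If $c$ is locked, then some cover has at least two static classes.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Otherwise all closed paths have excess at least some $\theta>0$. By Lemma \ref{cut} with $\rho=\theta/4L$, any long path can be shortened by a bounded number of steps while its excess drops by at least $\theta/2$. So the excess grows linearly with the length, contrary to the definition of $\alpha$.

(b) Take accumulation points $\xi,\xi'$ of the past and of the future of the sequence. They lie in $\cA$ by Lemma \ref{cut}. The rest follows from continuity and the triangle inequality.

(c) Let $z\in\cA$. Take closed paths starting at $z$, of length at least two, with excess tending to $0$. A limit $z^+$ of their second points satisfies $a(z,z^+)+\Phi(z^+,z)=0$, so it lies in the class of $z$. Iterating gives the first claim.

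If $z=z_0$, then
\[
\Phi(z_{-1},z^+)\ge\Phi(z_{-1},z)-\Phi(z^+,z)=a(z_{-1},z)+a(z,z^+).
\]
So $(z_{-1},z,z^+)$ and $(z_{-1},z,z_1)$ are both optimal. Lift them to minimizing configurations with the same first step. Both satisfy $\partial_2h(x_{-1},x_0)+\partial_1h(x_0,x_1)=0$, and the twist condition gives $z_1=z^+$.

(d) Take a prime $q$ not dividing $k$. Let $\Gamma=\{m:k\cdot m\equiv0 \bmod q\}$, and choose $m_0$ with $k\cdot m_0\equiv k_0\bmod q$. Let $m_1\in\Z^d\setminus\Gamma$. Every path between $z$ and $z+m_1$, in either direction, comes from a cycle with $k\cdot m\not\equiv k_0N \bmod q$. So for $z\in\cA$, the points $z$ and $z+m_1$ of $\cA$ are in different classes.
\end{proof}

The following is the form of the isolation lemma \cite{MVV} that we need.

\begin{lemma}\label{isolation}
Let $s_1,\dots,s_J$ be independent and uniform in $[0,1]$. Give the elements $P$ of a set the weights $f(P)+\sum s_in_i(P)$, where $f$ is bounded below and $n_i\ge0$. Consider the event that there are $P_1,\dots,P_J$, with weights within $\rho$ of the infimum, such that $n_i(P_i)\ge\tau$ and $n_j(P_i)=0$ for $j\ne i$. Its probability is at most $(2\rho/\tau)^{J-1}$.
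\end{lemma}

\begin{proof}
Let $g_i$ be the infimum of the weights of the $P$ with $n_i(P)\ge\tau$ and $n_j(P)=0$ for $j\neq i$. It depends only on $s_i$, and it increases with slope at least $\tau$. The event implies $|g_i(s_i)-g_1(s_1)|\le\rho$ for all $i$. Given $s_1$, this confines each other $s_i$ to an interval of length $2\rho/\tau$.
\end{proof}

Finally we recall some known results on the mechanical Lagrangians
\begin{equation}\label{mech}
L_b(y,v)=\tfrac12\|v\|^2-b\cdot v+U(y),\qquad y\in\T^s,\ b\in\R^s,
\end{equation}
where $\|\cdot\|$ is a Euclidean norm. Let $-\bar\alpha(b)$ be the infimum of the mean action of closed curves. Let $\bar\Phi(y,y')$ be the infimum of $\int(L_b+\bar\alpha(b))$ over the curves from $y$ to $y'$.

A \emph{subsolution} is a function $u$ with $u(y')-u(y)\le\bar\Phi(y,y')$. It \emph{calibrates} a curve if its increments along the curve equal those of $\int(L_b+\bar\alpha(b))$. The Aubry set $\bar\cA(b)$ is the union of the curves defined on $\R$ that are calibrated by all subsolutions. Static classes are defined as above.

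\begin{enumerate}
\item[(M1)] \cite{CI,FS} The function $\bar\alpha$ is convex, with minimum $\bar\alpha(0)=-\min U$. There is a $C^1$ subsolution. The $\omega$-limit set of a calibrated ray lies in $\bar\cA(b)$. The difference of two subsolutions is constant on each static class. Each class carries an ergodic minimizing measure.

\item[(M2)] (Maupertuis) For $e\ge\bar\alpha(0)$, we have $\bar\alpha(b)\le e$ if and only if every closed curve $\gamma$ has length at least $b\cdot[\gamma]$ in the metric $\sqrt{2(e+U)}\,\|\cdot\|$.

\item[(M3)] \cite{He,Ma1,Ba} Let $s=2$, let $U$ be smooth, $e>\bar\alpha(0)$, and $g\in\Z^2$ primitive. The maximum of $b\cdot g$ on $\{\bar\alpha\le e\}$ is the least length of a closed curve in the class $g$. The set $F(g,e)$ where it is attained is a non-degenerate segment, unless the shortest curves in the class $g$ foliate $\T^2$. Each of these curves carries a minimizing measure for $b\in F(g,e)$.

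\item[(M4)] \cite{BC} For a residual set of $U\in C^\infty(\T^2)$, every $L_b$ has at most three ergodic minimizing measures.
\end{enumerate}

\section{Proofs}

\subsection{Minimal heteroclinic orbits are isolated}

\begin{proposition}\label{finite}
Let $h_t$ be a family and let $2\le r<\infty$. For a residual set of $V\in C^r(\T^d)$, the following holds for $h_t+V$, for all $t$, all $c$ and all covers: there are finitely many static classes, and $\{z\in\cN:\Phi(z,z)\ge\theta\}$ is finite for every $\theta>0$.
\end{proposition}

\begin{proof}
It is enough to treat one cover and one compact cube $\Lambda$ of parameters $\lambda=(t,c)$. Let $D=\dim\Lambda$ and $J=D+2$. Constants $C$ may depend on these data, on $r$, and on a $C^1$ bound for $V$. Note that $a$ and $\alpha$ are Lipschitz in $\lambda$ and in $V\in C^0$.

For small $\eta>0$ put $\rho=\eta^{a_0}$, where $a_0\ge1$ is chosen below. Fix $N\le C\rho^{-2d}$ such that among any $N$ points of $X$, two are within $\rho^2$. A \emph{cheap loop} is a closed path of length at most $N$ and excess at most $\rho$. By Lemma \ref{cut}, if $\eta$ is small then
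\begin{equation}\label{loop}
\text{any $N$ consecutive interior points of a $\rho^2$-optimal path contain a cheap loop.}
\end{equation}

\emph{Step 1: there are few cheap loops.} Say that $V$ has property $P_\eta$ if for no $\lambda\in\Lambda$ are there $J$ cheap loops whose projections to $\T^d$ are at mutual distances at least $\eta$. By compactness, this property is open.

Take $n\le C\eta^{-d}$ smooth functions $\chi_i:\T^d\to[0,1]$ such that the sets $\{\chi_i=1\}$ cover $\T^d$. We require $\|\chi_i\|_{C^r}\le C\eta^{-r}$, and supports of diameter less than $\eta$ with bounded overlap. Let $W=\eta^{r+1}\sum s_i\chi_i$, with $s_i$ independent and uniform in $[0,1]$. Then $\|W\|_{C^r}\le C\eta$.

Suppose that $V+W$ fails $P_\eta$. At the nearest point of a fixed $\rho$-net of $\Lambda$, the $J$ loops have mean action within $C\rho$ of the infimum over closed paths. Each loop gives mean at least $1/n$ to some $\chi_i$, and this $\chi_i$ vanishes on the other loops. Apply Lemma \ref{isolation} to each point of the net and each choice of $J$ indices, with the other $s_i$ fixed. The probability of failure is at most
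\[
C\rho^{-D}n^J\bigl(C\rho\, n\,\eta^{-r-1}\bigr)^{J-1}.
\]
Since $J-1=D+1$, this tends to $0$ with $\eta$ if $a_0=a_0(d,D,r)$ is large.

\emph{Step 2: long paths can be shortened.} Put $N'=2J[\Z^d:\Gamma]N$, and let $V$ have $P_\eta$. We claim that every $\rho^2$-optimal path can be replaced by a $C\eta$-optimal path of length at most $N'$, with the same endpoints, whose new points all satisfy $\Phi(z,z)\le\rho$.

Take a maximal family of cheap loops with $\eta$-separated projections, and add their deck translates. This gives fewer than $J[\Z^d:\Gamma]$ loops, and every cheap loop comes within $\eta$ of one of them. Call an interior index \emph{marked} by one of these loops if the corresponding point is within $\eta$ of it. By (\ref{loop}), there is a marked index among any $N$ consecutive interior ones.

Let $i$ be the first marked index, marked by a loop $Z$. Let $j\ge i$ be the last index marked by $Z$. If $j>i$, choose $y,y'\in Z$ within $\eta$ of $z_i,z_j$. The arc of $Z$ from $y$ to $y'$ (all of $Z$ if $y=y'$) is $\rho$-optimal, because closed paths have non-negative excess. Move its endpoints to $z_i,z_j$ and substitute it for $(z_i,\dots,z_j)$. The excess increases by at most $\rho+4L\eta$.

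Continue with the first marked index after $j$. No loop is used twice, and the claim follows.

\emph{Step 3: there are few nearly optimal short paths.} Fix disjoint open balls $B_1',\dots,B'_{J'}$ in $\T^d$ and closed balls $B_i\subset B_i'$, all with rational data. The number $J'$ is chosen below. Say that $V$ has property $Q_\eta$ if there are no $\lambda\in\Lambda$, $\xi,\xi'\in X$ and $J'$ paths from $\xi$ to $\xi'$, of length at most $2N'$, such that:
\begin{itemize}
\item each has excess within $\sqrt\eta$ of the minimum over the paths from $\xi$ to $\xi'$ of length at most $2N'$;
\item the $i$-th has an interior point over $B_i$, and no interior point over $B_j'$ for $j\ne i$.
\end{itemize}
This property is open too. Fix $\tau>0$ and smooth $\psi_i\ge0$, supported in $B_i'$ and equal to $1$ on $B_i$. Let $W'=\tau\sum s_i'\psi_i$, with new independent uniform coefficients.

Suppose that $V+W'$ fails $Q_\eta$. Treat the number $\alpha$ as one more bounded parameter. Replace $(\lambda,\alpha)$ by a point of a fixed $(\eta/N')$-net, and $\xi,\xi'$ by points of a fixed $\eta$-net. All the excesses involved change by at most $C\eta$. The potential at the initial point is common to all paths and can be ignored. By Lemma \ref{isolation}, the probability of failure is at most
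\[
C(N'/\eta)^{D+1}\eta^{-2d}\bigl(4\sqrt\eta/\tau\bigr)^{J'-1}.
\]
Since $N'$ is bounded by a power of $1/\eta$, this tends to $0$ with $\eta$ if $J'=J'(d,D,r)$ is large.

Both estimates are uniform on $C^1$-bounded sets of potentials. So for small $\eta$, the potential $V+W+W'$ has $P_\eta$ and $Q_\eta$ with positive probability. Hence, for each system of balls and each $\eta_0>0$, the potentials having both properties for some $\eta<\eta_0$ form an open and dense set. Let $V$ belong to all these sets, which is a residual condition.

\emph{Step 4: conclusion.} Fix $\lambda$. Deck translations permute the static classes, so their projections are equal or disjoint. Through each $\xi\in\cA$ there are arbitrarily long closed paths of excess at most $\rho^2$. Their points satisfy $\Phi(\xi,z)+\Phi(z,\xi)\le\rho^2$, so they are close to the class of $\xi$ when $\rho$ is small. By (\ref{loop}) they contain cheap loops. Thus $P_\eta$, for arbitrarily small $\eta$, excludes $J$ classes with disjoint projections. So there are finitely many classes.

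Suppose that $\{z\in\cN:\Phi(z,z)\ge\theta\}$ is infinite. By Lemma \ref{facts}(b), there are $\xi,\xi'$ and infinitely many such $z$, with distinct projections, for which $\Phi(\xi,z)+\Phi(z,\xi')=\Phi(\xi,\xi')$. For each $z$, take a sequence of paths from $\xi$ to $\xi'$ through $z$ whose excess tends to $\Phi(\xi,\xi')$.

By Lemma \ref{cut}, the interior points $y$ of such a path with $\Phi(y,y)\ge\theta/2$ are eventually $\theta/8L$-separated. Along a subsequence they converge to a set $S(z)$ with at most $M$ elements, where $M$ is independent of $z$. Join $z$ to $z'\neq z$ if $\pi z'\in\pi S(z)$. A graph with $n$ vertices and at most $Mn$ edges has an independent set of size at least $n/(2M+1)$. So we can find $z^1,\dots,z^{J'}$ with $\pi z^j\notin\pi S(z^i)$ for $i\ne j$.

Choose the balls with $\pi z^j\in B_j$, and so small that $\Phi(y,y)>\theta/2$ over $B'_j$ and $\overline{B_j'}$ misses $\pi S(z^i)$ for $i\neq j$. Late paths in the sequence of $z^i$ have no interior point over $B_j'$ for $j\ne i$. Take a small $\eta$ for which $P_\eta$ and $Q_\eta$ hold, and apply Step 2 to the parts of such a path before and after $z^i$. The new points are not over any $B_j'$. The resulting $J'$ paths contradict $Q_\eta$.
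\end{proof}

\subsection{Connecting orbits}

Consider functions $\Theta$ from the space of all configurations to $\R\cup\{+\infty\}$. Call $\Theta$ \emph{admissible} if it is invariant under a finite index group $\Gamma$ of integer translations, its sublevel sets are compact modulo $\Gamma$, and it is finite at some configuration with any prescribed ends. A \emph{$\sigma$-minimizer} is a configuration where $\Theta$ is within $\sigma$ of its minimum over the configurations with the same ends. A \emph{minimizer} is a $0$-minimizer.

\begin{description}
\item[Definitions:] A \emph{bridge} from $c$ to $c'$ is an admissible $\Theta$ such that $\Theta-A_{c,c'}$ has a local maximum at every minimizer. We write $c\sim c'$ if finite chains of bridges lead from $c$ to $c'$ and from $c'$ to $c$.

A \emph{pin} at $c$ consists of an admissible $\Theta$, a map $\kappa:\mathcal D\to\R^d$ on $\mathcal D=\{\Theta<\infty\}$, and a number $\sigma>0$, such that:

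$\bullet$ $\mathcal D$ is compact modulo $\Gamma$, the functions $\Theta$ and $\kappa$ are continuous on it, and $\kappa(x+m)=\kappa(x)+m$ for $m\in\Gamma$;

$\bullet$ every $\sigma$-minimizer is interior to $\mathcal D$, and both $\Theta-A_{c,c}$ and $\kappa$ are constant near it.
\end{description}

The restriction of $A_{c,c}$ to configurations of one fixed length is a bridge from $c$ to $c$. We call it \emph{trivial}.

\begin{lemma}\label{chain}
Given a chain of bridges from $c$ to $c'$, there is an orbit with $x_N\equiv x_0$ and $p_N-p_0=c'-c$. Its configuration is a concatenation of translates of minimizers of the bridges.
\end{lemma}

\begin{proof}
Let $\Theta_i$ lead from $c_{i-1}$ to $c_i$. Minimize $\sum\Theta_i(x^i)$ over the lists of configurations whose ends match cyclically in $\T^d$. The minimum is attained, and each $x^i$ is then a minimizer. So $\sum A_{c_{i-1},c_i}(x^i)$ has a local minimum there.

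Varying interior points shows that each piece is an orbit. Varying an intermediate junction shows that the momenta agree there. Varying the last junction gives $p_N-c'=p_0-c$.
\end{proof}

\begin{lemma}\label{open}
If there is a pin at $c$, then $c'\sim c$ for all $c'$ near $c$. The existence of a pin is an open condition on $(t,c,V)$, for the $C^0$ topology on $V$.
\end{lemma}

\begin{proof}
For $c',c''$ near $c$, the function
\[
\Theta+(c'-c)\cdot(x_0-\kappa)-(c''-c)\cdot(x_N-\kappa)
\]
is within $\sigma/2$ of $\Theta$ on $\mathcal D$. Its minimizers are therefore $\sigma$-minimizers of $\Theta$, and it is a bridge from $c'$ to $c''$. For the second claim, add to $\Theta$ the change of $A_{c,c}$ and replace $\sigma$ by $\sigma/2$.
\end{proof}

\begin{lemma}\label{pin}
If the conclusion of Proposition \ref{finite} holds, then there is a pin at every locked class.
\end{lemma}

\begin{proof}
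Use the cover of Lemma \ref{facts}(d), and let $S$ be a static class. There are finitely many classes, and $\cN\setminus\cA$ is countable. So there is a continuous $\chi:X\to[0,1]$ which equals $1$ on $S$, equals $0$ on the other classes, and takes only the values $0,1$ on an open set $\Omega\supset\cN\cup\cA$.

Let $Y$ be the set of points $z_0$ of semi-static sequences with $\chi(z_0)\neq\chi(z_1)$. It is compact, and it misses $\cA$ by Lemma \ref{facts}(c). Hence it is finite. Choose $r_0>0$ such that its lift $\widetilde Y\subset\R^d$ is $3r_0$-separated.

By compactness there are $R$ and $\sigma_0>0$ such that every $\sigma_0$-optimal path $(z_{-R},\dots,z_R)$ has $z_0\in\Omega$, and has $\dist(z_0,Y)<r_0$ if $\chi(z_0)\ne\chi(z_1)$. There is also $R'$ such that any two points are joined by a $\sigma_0/2$-optimal path of length at most $R'$.

For a configuration with path $(z_j)$, let $n_1$ and $n_0$ be the sums of $\chi(z_j)$ and of $1-\chi(z_j)$ over $R\le j\le N-R$. Put
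\[
\Theta=E_c+\gamma\bigl[(M-n_0)_++(M-n_1)_++N/10\bigr].
\]
This function is continuous and admissible. Replacing a subpath of length $2R$ by one of length at most $R'$ changes the bracket by a bounded amount, independent of $M$. So we can fix $\gamma>0$ such that all subpaths of length $2R$ of minimizers are $\sigma_0$-optimal. All the points counted in $n_0$ and $n_1$ then lie in $\Omega$. Thus $\Theta-A_{c,c}$ is constant near each minimizer.

A competitor that spends $M+R$ steps in $S$ and $M+R$ steps in another class, as in Lemma \ref{facts}(c), has $\Theta\le C+\gamma M/2$ for large $M$. If $n_0n_1=0$, then $\Theta\ge\gamma M-C$. So for large $M$, every minimizer has a first index $j\in[R,N-R)$ with $\chi(z_j)\ne\chi(z_{j+1})$. Let $\kappa-jm_0$ be the point of $\widetilde Y$ nearest to $x_j-jm_0$. This defines a locally constant equivariant map $\kappa$ near the set of minimizers, which is compact modulo $\Gamma$.

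Extend $\kappa-x_0$ continuously by a cutoff. Set $\Theta=+\infty$ outside a large sublevel set. A limit of $\sigma$-minimizers with $\sigma\to0$ is a minimizer, so any small $\sigma$ has the required property.
\end{proof}

\begin{proof}[Proof of Theorem \ref{general}]
Fix a compact cube $\Lambda$, a pair $(k,k_0)$ and $\theta>0$. Being locked to $(k,k_0)$ with constant $\theta$ is a closed condition on $(t,c,V)$. Consider the potentials for which every $(t,c)\in\Lambda$ satisfying it has a pin. They form a $C^0$-open set by Lemma \ref{open}. This set is dense in $C^r$ for every finite $r$, by Proposition \ref{finite} and Lemma \ref{pin}. Hence it is also dense in $C^\infty$.

A countable intersection gives a residual set $\cG$ of potentials for which every locked class of every $h_t+V$ has a pin. By Lemma \ref{open}, the classes in a connected set of locked classes are all equivalent. Lemma \ref{chain} gives the orbit.
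\end{proof}

From now on $h=\frac12|x'-x|^2+\eps V(x)$, with $\eps>0$, and $\delta=\sqrt\eps$. Multiplying $h$ and $c$ by the same positive number does not affect locking, pins or bridges. So we let $\cG$ be the above set for the family $|x'-x|^2/2\eps$. For $V\in\cG$, every locked class has a pin, \emph{for all $\eps>0$}. It remains to find enough locked classes.

\subsection{Averaging}

Let $K$ be an integer $s\times d$ matrix of rank $s$. Let $U$ be the average of $V$ over the fibers of $K:\T^d\to\T^s$. We use (\ref{mech}) with the norm $\|v\|=\min\{|w|:Kw=v\}$.

Suppose that $K\omega\in\Z^s$ and $c=\omega+\delta K^Tb$. Define $\alpha_\eps(b)$ by
\[
\alpha(c)=c\cdot\omega-\tfrac12|\omega|^2+\eps\alpha_\eps(b).
\]
To a configuration associate the piecewise linear curve with $\xi(j\delta)=x_j-j\omega$, and the \emph{slow curve} $y=K\xi$. Expanding the square gives
\begin{equation}\label{rescale}
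\delta^{-1}E_c(x)=\int_0^{N\delta}\bigl(\tfrac12|\dot\xi|^2-b\cdot\dot y+\alpha_\eps(b)\bigr)\,dt+\delta\sum_{j<N}V(x_j).
\end{equation}

An \emph{averaging sequence} consists of $\eps_n\to0$, $b_n\to b$, $V_n\to V$ uniformly, and $\omega_n$ with $K\omega_n\in\Z^s$, such that
\[
\dist(k\cdot\omega_n,\Z)/\delta_n\to\infty\quad\text{for all }k\in\Z^d\setminus K^T\Z^s .
\]
We put $c_n=\omega_n+\delta_nK^Tb_n$.

\begin{lemma}\label{average}
Along an averaging sequence, $\alpha_{\eps_n}(b_n)\to\bar\alpha(b)$, and the following hold.
\begin{enumerate}
\item[(a)] If $N_n\delta_n\to T$ and $\delta_n^{-1}E_{c_n}$ is bounded above, then a subsequence of the slow curves converges uniformly modulo $\Z^s$. The limit satisfies $\int(L_b+\bar\alpha(b))\le\liminf\delta_n^{-1}E_{c_n}$.
\item[(b)] Let $y:[0,T]\to\T^s$ be piecewise $C^1$, and let $x_n,x_n'\in\T^d$ satisfy $Kx_n\to y(0)$ and $Kx_n'\to y(T)$. There are configurations with ends $x_n,x'_n$ such that $N_n\delta_n\to T$, the slow curves tend to $y$, and $\delta_n^{-1}E_{c_n}\to\int(L_b+\bar\alpha(b))$.
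\end{enumerate}
\end{lemma}

\begin{proof}
If $N\delta_n$ and $\int|\dot\xi|^2$ are bounded, then $\delta_n\sum V_n(x_j)-\int U(y)\to0$ uniformly. It suffices to check this for $V_n=V=e^{2\pi ik\cdot x}$. For $k\in K^T\Z^s$ the sum is a Riemann sum. For other $k$, summation by parts bounds it by $C\delta_n/\dist(k\cdot\omega_n,\Z)$.

First omit the terms $\alpha_\eps$ and $\bar\alpha$. Then (a) follows from (\ref{rescale}), weak compactness in $H^1$, and $|\dot\xi|\ge\|\dot y\|$.

For (b), let $\xi$ start at $x_n$, with $K\dot\xi=\dot y$ and $|\dot\xi|=\|\dot y\|$. For each $\tau>0$, Weyl's criterion shows that the points $j\omega_n$ with $T\le j\delta_n\le T+\tau$ become equidistributed in $\ker K\subset\T^d$. So we can choose $N_n$ with $N_n\delta_n\to T$ and $\xi(T)+N_n\omega_n-x_n'\to0$ in $\T^d$. Rescale time and add a linear correction tending to zero.

Applying (b) to closed curves gives $\liminf\alpha_{\eps_n}(b_n)\ge\bar\alpha(b)$. Every curve of duration $T$ has action at least $-T\bar\alpha(b)-C$. Cut repeated cycles into pieces of length $\lfloor T/\delta_n\rfloor$, apply (a), and let $T\to\infty$. This gives the opposite inequality, and the omitted terms can be restored.
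\end{proof}

Let $l\in\Z^s$ be primitive. We call $b$ \emph{$l$-thin} if $\bar\cA(b)$ has finitely many static classes and some continuous $\zeta:\T^s\to\T^1$, homotopic to $y\mapsto l\cdot y$, omits a value on $\bar\cA(b)$.

\begin{lemma}\label{thin}
If $b$ is $l$-thin, then along any averaging sequence $c_n$ is eventually locked to $(K^Tl,\ l\cdot K\omega_n)$.
\end{lemma}

\begin{proof}
Otherwise, along a subsequence, there are cycles of excess at most $\eps_n^2$ along whose slow curves $\zeta$ has non-zero degree. Extend them periodically. Shift time so that the slow curves satisfy $\zeta(y_n(t_n))=\zeta_0$ for some $t_n\to0$, where $\zeta_0$ is the omitted value.

Let $\Phi_n$ be Ma\~n\'e's potential on $\T^d$. Put $u_n=\delta_n^{-1}\Phi_n(x^n,\cdot)$, where $x^n$ is a point of the $n$-th cycle. By Lemma \ref{average}(b),
\[
\delta_n^{-1}\Phi_n(x,x')\le\bar\Phi(Kx,Kx')+o(1)
\]
uniformly. By the triangle inequality and the Arzel\`a--Ascoli argument, a subsequence of $u_n$ converges uniformly to $u\circ K$, where $u$ is a subsolution.

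A window of length $T/\delta_n$ lies within $O(1/\delta_n)$ periods. So its excess, divided by $\delta_n$, is at most the increment of $u_n$ plus $o(1)$. By Lemma \ref{average}(a), any sequence of time shifts of the $y_n$ has a subsequence converging locally uniformly to a curve calibrated by $u$. Let $y$ be such a limit of the $y_n$ themselves. Then $y(0)\notin\bar\cA(b)$, so some subsolution $u'$ does not calibrate $y$.

The function $f=u-u'$ is non-decreasing along curves calibrated by $u$. It is not constant along $y$, and it takes finitely many values on $\bar\cA(b)$. Choose an interval $[f_0-\sigma,f_0+\sigma]$, free of these values, in the interior of $f(y(\R))$. There is $T$ such that every calibrated curve with $f\ge f_0$ at time $0$ has $f\ge f_0+\sigma$ at time $T$. Indeed, otherwise a limit would give a calibrated ray in $\{f_0\le f\le f_0+\sigma\}$, contrary to (M1).

So for large $n$, whenever $f(y_n(t))\ge f_0$, we have $f(y_n(t+T))\ge f_0$, and $f(y_n)\ge f_0-\sigma$ on $[t,t+T]$. But $f\circ y_n$ is periodic and takes values above $f_0$ and below $f_0-\sigma$. This is a contradiction.
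\end{proof}

\begin{lemma}\label{flat}
If $\bar\cA(b)$ has finitely many static classes and $\bar\alpha$ is constant on $[b-tl,b+tl]$ for some $t>0$, then $b$ is $l$-thin.
\end{lemma}

\begin{proof}
Let $u_\pm$ be subsolutions for $b\pm tl$. Put $u=(u_++u_-)/2$ and $\zeta=l\cdot y+(u_+-u_-)/2t$. Along any curve,
\[
\int(L_b+\bar\alpha(b))-\Delta u\ \ge\ t\,|\Delta\zeta|,
\]
where $\Delta$ denotes the real increment. Two points of one static class are joined by curves for which the left side is arbitrarily small. So $\zeta$ is constant modulo $1$ on each class.
\end{proof}

\begin{lemma}\label{single}
Let $k\in\Z^d\setminus\{0\}$. Suppose that the average of $V_0$ over the fibers of $x\mapsto k\cdot x$ has a unique minimum. Then the following holds for all large $R$. If $\|V-V_0\|_{C^0}<1/R$, $\eps<1/R$, $k_0\in\Z$, $|k\cdot c-k_0|\le\delta/R$, and
\begin{equation}\label{trim}
\dist(k'\cdot c,\Z)\ge R\delta\quad\text{for all }k'\in\Z^d\setminus\Z k\text{ with }|k'|\le R,
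\end{equation}
then $c$ is locked to $(k,k_0)$.
\end{lemma}

\begin{proof}
Counterexamples with $R\to\infty$ would form an averaging sequence with $K=k^T$ and $b=0$. The limit Aubry set is one point, so Lemma \ref{thin} applies.
\end{proof}

\subsection{Double resonances}

Fix $\omega$ whose resonance lattice $\{k\in\Z^d:k\cdot\omega\in\Z\}$ has rank two. Let the rows of $K$ be a basis of this lattice, and put $c(b)=\omega+\delta K^Tb$.

We call $b$ \emph{$l$-stable} for $V$ if there are $\eps_0>0$ and a neighborhood of $(V,b)$ in $C^0\times\R^2$ on which the class is locked to $(K^Tl,l\cdot K\omega)$ for all $\eps<\eps_0$. We call $b$ \emph{stable} if it is $l$-stable for some $l$. Stability is an open condition. By Lemma \ref{thin}, $l$-thin points are $l$-stable. By compactness:

\begin{quote}
$(*)$ If $b,b'$ lie in a compact connected set of points that are stable for $V$, then $c(b)\sim c(b')$ for all potentials of $\cG$ that are $C^0$-close to $V$ and all small $\eps$.
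\end{quote}

Fix primitive $l,g\in\Z^2$ with $l\cdot g=0$.

\begin{lemma}\label{channel}
If $U$ is as in (M4), then the set
\[
G=\{b:\ b\text{ is $l$-stable},\ b\cdot g>0,\ \bar\alpha(b)>\bar\alpha(0)\}
\]
is open and connected, and it meets $F(g,e)$ for every $e>\bar\alpha(0)$.
\end{lemma}

\begin{proof}
By (M3) and (M4), $F(g,e)$ is a non-degenerate segment parallel to $l$. By Lemma \ref{flat}, its relative interior lies in $G$.

If $c$ is locked to $(k,k_0)$, testing with cycles of small excess gives $\alpha(c+tk)\ge\alpha(c)+tk_0$ for all $t$. Passing to the limit, each $b\in G$ minimizes $\bar\alpha$ on the line $b+\R l$. This line therefore supports the sublevel set through $b$. Since $b\cdot g>0$, we get $b\in F(g,\bar\alpha(b))$.

So the fibers of $\bar\alpha:G\to(\bar\alpha(0),\infty)$ are non-empty intervals. This map is open, because a convex function has no local extremum above its minimum. Hence $G$ is connected.
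\end{proof}

We now prepare the bottom of this channel. Start with a smooth $U_0\ge0$ that vanishes at only one point $O$. Let $b_*$ maximize $b\cdot g$ on $\{\bar\alpha=0\}$. Letting $e\to0$ in (M3), we see that $b_*\cdot g>0$ is the infimum of the lengths of closed curves in the class $g$, for the metric $\sqrt{2U_0}\,\|\cdot\|$. This metric makes $\T^2$ a compact length space with its usual topology, so the infimum is attained.

A shortest curve either avoids $O$, or splits at $O$ into finitely many non-contractible loops. By (M2), each loop has length exactly $b_*\cdot g_i$, where $g_i$ is its class. Parametrized with zero energy, these curves are periodic orbits or orbits homoclinic to $O$, and every subsolution calibrates them.

Let $u$ be a $C^1$ subsolution for $(U_0,b_*)$, and put $\mathbf v=KK^T(b_*+du)$. Calibrated curves solve $\dot y=\mathbf v(y)$. So our orbits are embedded, and distinct ones are disjoint. By Carath\'eodory's theorem, one of the following holds:
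\begin{enumerate}
\item[(I)] one of the curves, $\Sigma_1$, has as its class a positive multiple of $g$;
\item[(II)] two of the loops, $\Sigma_1$ and $\Sigma_2$, have independent classes $g_1,g_2$, and $g$ is a combination of $g_1,g_2$ with positive coefficients.
\end{enumerate}
Let $\Sigma$ be the union of $O$ and these one or two curves. Take an arbitrarily small smooth $W\ge0$ with zero set $\Sigma$. We call $U=U_0+W$ \emph{prepared}. Its Lagrangian satisfies
\begin{equation}\label{strict}
L_{b_*}(y,v)-du(y)\cdot v\ \ge\ \tfrac12\|v-\mathbf v(y)\|^2+W(y).
\end{equation}
So $\bar\alpha(b_*)=0$ and $\bar\cA(b_*)=\Sigma$, with at most two static classes.

\begin{lemma}\label{edge}
Let $U$ be prepared. In case (I), the point $b_1=b_*$ is $l$-stable. In case (II), there are stable points $b_1$ arbitrarily close to $b_*$. In both cases $b_1$ can be taken such that $\bar\alpha(b_1)=0$, the function $\bar\alpha$ takes positive values arbitrarily near $b_1$, and the whole segment $[0,b_1]$ is stable.
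\end{lemma}

\begin{proof}
In case (I), the map $l\cdot y$ is null-homotopic on $\Sigma$. So $b_*$ is $l$-thin.

In case (II), take a primitive $l_1$ with $l_1\cdot g_1=0<l_1\cdot g_2$. Take a small box that misses $\Sigma_1$ and is crossed once by $\Sigma_2$, with a coordinate that increases along $\mathbf v$. Define a smooth circle-valued function near $\Sigma$ as follows. It is $0$ outside the box. Inside, it is a non-decreasing function of that coordinate, going from $0$ to $l_1\cdot g_2$.

Near $\Sigma$ this function is homotopic to $l_1\cdot y$. So its differential extends to a closed form $\vartheta$ on $\T^2$ of class $l_1$, with $\vartheta(\mathbf v)\ge C^{-1}\|\vartheta\|$ near $\Sigma$. By (\ref{strict}),
\[
L_{b_*}-du+t\vartheta\ \ge\ W+t\vartheta(\mathbf v)-\tfrac12t^2\|\vartheta\|^2 .
\]
For small $t>0$ the right side is non-negative. It is positive off $\Sigma$ and at some point of $\Sigma_2$. So $b_1=b_*-tl_1$ has $\bar\alpha(b_1)=0$ and Aubry set $\Sigma_1\cup\{O\}$. Thus $b_1$ is $l_1$-thin.

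In both cases $\Sigma_1$ has length $b_1\cdot[\Sigma_1]$. By (M2), $\bar\alpha(b)>0$ whenever $(b-b_1)\cdot[\Sigma_1]>0$. Finally, let $u_1$ be a $C^1$ subsolution for $b_1$, and let $0\le t<1$. Then $L_{tb_1}-t\,du_1\ge(1-t^2)U$. So $\bar\cA(tb_1)=\{O\}$, and $tb_1$ is stable.
\end{proof}

In case (II) we need to pass from one channel to another.

\begin{lemma}\label{passage}
Let the average $U$ of $V$ be prepared, in case (II). There is a ball $B$ centered at $b_*$ such that the following holds for all potentials $C^0$-close to $V$ and all small $\eps$. If $b,b'\in B$ satisfy $\alpha_\eps(b)=\alpha_\eps(b')>\alpha_\eps(0)$, and there are pins at $c=c(b)$ and $c'=c(b')$, then there is a bridge from $c$ to $c'$.
\end{lemma}

\begin{proof}
Fix a lift $\widetilde O$ of $O$. Let $Q\subset\R^2$ be a closed disc centered at $\widetilde O$, so small that every lift of $\Sigma_1$ or $\Sigma_2$ that meets $Q$ has $\widetilde O$ as an end. Let $(\Theta_1,\kappa_1)$ and $(\Theta_2,\kappa_2)$ be the pins, with a common $\sigma$. Put $\beta=\delta(b'-b)$.

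\emph{The function.} Consider data $(P,x,P',\mu)$ of the following kind. The configurations $P$ and $P'$ are in the domains of the two pins. The last point $P_+$ of $P$ is congruent to $x_0$, and the first point $P'_-$ of $P'$ is congruent to $x_N$. The vector $\mu\in\Z^2$ satisfies $y_j:=K(x_j-j\omega)\in\mu+Q$ for some $0<j<N$. Put
\[
\nu=y_0+K(\kappa_1(P)-P_+),\qquad \nu'=y_N+K(\kappa_2(P')-P'_-).
\]
Since $\alpha(c')-\alpha(c)=(c'-c)\cdot\omega$, we have
\begin{align}
I&:=A_{c,c'}(x)+N\alpha(c')+\beta\cdot\mu\notag\\
&\phantom{:}=E_c(x_0,\dots,x_j)+E_{c'}(x_j,\dots,x_N)-\beta\cdot(y_j-\mu).\label{middle}
\end{align}
Give the data the value
\[
\Theta_1(P)+I+\Theta_2(P')+\gamma(M-|\mu-\nu|)_++\gamma(M-|\mu-\nu'|)_++\gamma'N .
\]
For a configuration, let $\Theta$ be the least value over the ways of writing it as a concatenation of translates of such $P,x,P'$. Modulo the symmetries there are finitely many ways. As $I$ is bounded below, $\Theta$ is admissible.

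\emph{The constants.} The vectors $\nu-y_0$ and $\nu'-y_N$ are bounded. So we can fix $0<\gamma\le\eps$ such that $P$ and $P'$ are $\sigma$-minimizers of their pins in every minimizer of $\Theta$.

Cycles of small $E_c$-excess have non-zero slow displacement. Otherwise, since $\alpha_\eps(b)>\alpha_\eps(0)$, they would have negative excess for the class $\omega$, by (\ref{rescale}). The same holds for $c'$. Repeating such cycles gives competitors with $|\mu-\nu|\ge M$, $|\mu-\nu'|\ge M$, and $I$ bounded independently of $M$.

Take $M$ large, and then $0<\gamma'\le\eps^2$ small. In a minimizer, both excesses in (\ref{middle}) are then bounded independently of $M$, while $|y_j-y_0|$ and $|y_N-y_j|$ exceed $M/2$. So we can ensure that $j\ge1/\eps$ and $N-j\ge1/\eps$.

Near a minimizer, $\nu$ and $\nu'$ are constant. So $\Theta$ is a bridge provided that each minimizer has some $y_j$ in the \emph{interior} of $\mu+Q$.

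\emph{The constraint is not active.} Suppose that this fails along a sequence with $\eps\to0$, $b,b'\to b_*$, and potentials tending to $V$. Center the slow curves at time $j\delta$ and subtract $\mu$. Use Lemma \ref{average}(b) to replace the part over $[-T,T']$ by a competitor that passes over $O$ and changes class there. After division by $\delta$, the penalties and the last term of (\ref{middle}) change by $o(1)(1+\int|\dot y|)$.

By (\ref{rescale}) and Lemma \ref{average}(a), a subsequence converges to a curve $y:\R\to\R^2$. It has $y(0)\in Q$, it never enters the interior of $Q$, and
\[
\int_{-T}^{T'}L_{b_*}\le\bar\Phi(y(-T),O)+\bar\Phi(O,y(T'))\quad\text{for all }T,T'>0 .
\]
So the right side of (\ref{strict}) has finite integral along $y$. Limits of far time shifts of $y$ therefore follow $\mathbf v$ inside $\Sigma$, and $y$ accumulates on $O$ in both time directions. Letting $T,T'\to\infty$ along such times shows that this integral is zero.

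Thus $y$ is the constant $\widetilde O$, or a lift of $\Sigma_1$ or $\Sigma_2$. By the choice of $Q$ it enters the interior of $Q$, a contradiction.
\end{proof}

\begin{proposition}\label{double}
Let $\cV\subset C^r(\T^d)$ be $C^0$-open, and let $b_0\cdot g>0$. Suppose that for every $V\in\cV$, the point $b_0$ is $l$-stable and $\bar\alpha(b_0)>\bar\alpha(0)$. Then there is a $C^0$-open, $C^r$-dense subset $\cV'\subset\cV$ such that, for each $V\in\cV'\cap\cG$, we have $c(b_0)\sim\omega$ for all small $\eps$.
\end{proposition}

\begin{proof}
We can change the average of a potential at will by adding a function of $Kx$. So the smooth potentials $V_1$ with prepared average, up to an irrelevant constant, are dense. Fix such a $V_1\in\cV$. Let $V_2$ be a sufficiently close smooth potential whose average satisfies (M4). It is enough to prove the conclusion on a $C^0$-neighborhood of $V_2$. Let $G$ be the set of Lemma \ref{channel} for $V_2$. It contains $b_0$.

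Take $b_1$ from Lemma \ref{edge}, and a small closed ball $B_1$ of stable points around it. In case (II), take $B_1\subset B$. Choose $b^+\in B_1$ with $\bar\alpha(b^+)>0$. These choices are made for $V_1$, and $B_1\cup[0,b_1]$ remains stable for $V_2$.

In case (I) we have $b^+\in G$. So $b_0$ is joined to $0$ by a path of stable points, and $(*)$ applies.

In case (II), for $V_1$, the set $\{\bar\alpha=0\}$ lies in $\{b:(b-b_*)\cdot g_i\le0,\ i=1,2\}$. So $b_*$ is the only maximum point of $b\cdot g$ on it. We can therefore fix $0<e<\bar\alpha(b^+)$ with $F(g,e)$ in the interior of $B$. For $V_2$ we still have $F(g,e)\subset B$ and
\[
\bar\alpha(0)\le\bar\alpha(b_1)<e<\bar\alpha(b^+).
\]
Pick $b\in G\cap F(g,e)$.

Consider a potential of $\cG$ near $V_2$ and a small $\eps$. By Lemma \ref{average} and the intermediate value theorem, there is $b'\in[b_1,b^+]$ with $\alpha_\eps(b')=\alpha_\eps(b)>\alpha_\eps(0)$. Both classes are locked, so they have pins. Lemma \ref{passage}, used in both directions, gives $c(b)\sim c(b')$. By $(*)$, $c(b_0)\sim c(b)$ and $c(b')\sim\omega$.
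\end{proof}

\subsection{Proof of Theorem \ref{main}}

Fix a prime $q$. Consider the hyperplanes $\Pi=\{c:k\cdot c=k_0\}$, where $k$ is $q$ times the first or the second coordinate vector, and $k_0$ is an integer not divisible by $q$. Since $d\ge2$, their union is connected. It is also $\Z^d$-invariant and $1/q$-dense.

A dense set of potentials $V_0$ satisfies the hypothesis of Lemma \ref{single} for both vectors $k$. Fix such a $V_0$, a corresponding $R\ge q$, and $\cV=\{V:\|V-V_0\|_{C^0}<1/R\}$.

Cut each $\Pi$ along the hyperplanes $k'\cdot c\in\Z$, where $|k'|\le R$ and $k'$ is not parallel to $k$. This gives bounded convex chambers, finitely many modulo $\Z^d$. The \emph{core} of a chamber is the convex subset where (\ref{trim}) holds. For $V\in\cV\cap\cG$ and $\eps<1/R$, the points of a core are locked, hence equivalent to each other.

In each wall between two adjacent chambers, choose a point $\omega$ whose resonance lattice has rank exactly two. Do the same in each intersection of two non-parallel hyperplanes $\Pi$. The substitution $x_j\mapsto x_j+jm$ shows that $\sim$ is invariant under integer translations. So only finitely many points $\omega$ need to be considered.

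Let $\omega\in\Pi$ be one of them, and write $k=K^Tl$. The vector $l$ is primitive, because $(k,k_0)$ is. For each of the two primitive vectors $g$ with $l\cdot g=0$, put $b_0=R_1(KK^T)^{-1}g$, with $R_1>2R$ large. For small $\eps$, the two classes $c(b_0)$ lie in the cores of the two chambers of $\Pi$ adjacent to $\omega$.

Lemma \ref{single} applies to $c(b)$ for all $b$ near $b_0$, so $b_0$ is $l$-stable throughout $\cV$. Also $b_0\cdot g>0$, and $\bar\alpha(b_0)>\bar\alpha(0)$ if $R_1$ is large. Apply Proposition \ref{double} finitely many times, and then let $V_0$ vary. We obtain an open and dense set $\mathcal O_q\subset C^r(\T^d)$ such that, for $V\in\mathcal O_q\cap\cG$ and all small $\eps$, all points of all cores are equivalent.

Now let $V\in\cG\cap\bigcap_q\mathcal O_q$, and fix $q$ much larger than $1/\eta$. Choose points $c^1,\dots,c^n$ in the open chambers, $2/q$-dense modulo $\Z^d$, each with resonance lattice exactly $\Z k$. For small $\eps$, these points and all their integer translates lie in cores. So for every $w\in\Z^d$ there is a chain of bridges from $c^1$, through all the $c^i$, to $c^1+w$. At each $c^i$ insert a trivial bridge of length $\lceil1/\delta\rceil$. Lemma \ref{chain} gives an orbit with $x_N\equiv x_0$ and $p_N=p_0+w$.

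Comparison with a straight configuration shows that each minimizer of the $i$-th trivial bridge has a step with $|x_{j+1}-x_j-c^i|\le C\delta$. The multiples of $c^i$ are dense in $\{x\in\T^d:k\cdot x=0\}$. So the first $n_0$ of them are $2/q$-dense in $\T^d$, for some $n_0$ independent of $\eps$. For small $\eps$, our orbit follows the rotation by $c^i$ within $O(\delta)$ for $n_0$ steps, with momentum $c^i+O(\delta)$. Hence it is $\eta$-dense in $\T^{2d}$.

To include $\eps<0$, intersect the residual set with its image under $V\mapsto-V$. \qed

\section{Examples and applications}

1) Both restrictions in Theorem \ref{main} are necessary. For $d=1$, smooth $V$ and small $\eps$, KAM circles keep the momentum bounded. The same is then true in every dimension for the uncoupled potentials $V_0(x)=\sum V_i(x^i)$, with smooth $V_i$.

\medskip
2) Theorem \ref{general} also applies far from integrability. Let $d\ge2$, let $V_0=\sum_i(1-\cos2\pi x^i)$, and let $\mathcal J\subset(0,\infty)$ be a compact interval. We claim that if $V$ is $C^0$-close to $V_0$ and $\eps\in\mathcal J$, then every class with an integer coordinate is locked.

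By symmetry and integer translation, assume that $c$ is bounded and its first coordinate is $0$. If the claim failed, there would be potentials tending to $V_0$, and cycles with excess tending to $0$ that wind in the first coordinate. Extend these cycles periodically. Any limit of their time shifts minimizes the uncoupled action on every segment, for fixed length and ends.

The first coordinate of such a limit has finite total action, so it tends to $0$ modulo $1$ in both time directions. Comparison with a constant sequence then shows that it is a constant integer. So eventually the cycles do not wind in that coordinate, a contradiction.

The classes with an integer coordinate form a connected set. Therefore one generic small coupling of $d$ standard maps produces periodic orbits with every vertical displacement $w\in\Z^d$, for all $\eps\in\mathcal J$ simultaneously. This includes the parameters at which each uncoupled map still has invariant circles.

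\end{document}
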